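\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\KK}{\mathbf K}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\DeclareMathOperator{\val}{val}

\title{Hilbert functions and resolutions\\ for ideals of $15$ fat points in $\PP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjectures for the Hilbert function and the minimal free resolution of the $m$th symbolic power of the ideal of $n$ general points of $\PP^2$ in the case $n=15$, for every $m$. For $n>9$, the published results covering all $m$ require $n$ to be a square. The proof also gives a circular arc in the boundary of the nef cone of $\PP^1\times\PP^1$ blown up at eleven very general points.
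\end{abstract}

\section{Introduction}

Fix $n$ general points of $\PP^2$, and let $I_{(n,m)}\subset R=\CC[\PP^2]$ be the ideal of forms vanishing to order at least $m$ at each of them. Its Hilbert function is $h_{(n,m)}(t)=\dim (I_{(n,m)})_t$. For $n\ge10$ there are simple conjectures both for this function and for the minimal free resolution of $I_{(n,m)}$.

Most of what is known requires $m$ to be small or $n$ to be a square. Dumnicki \cite{D1} determined $h_{(n,m)}$ for $m\le42$, and resolutions for $m\le3$ are treated in \cite{GGR}, \cite{Id} and \cite{BI}. For each square $n>9$, Harbourne and Ro\'e \cite{HR} found the Hilbert function for infinitely many $m$, together with the resolution when $n$ is even. The Hilbert function for squares was later obtained for all $m$ (\cite{CM2}, \cite{Ev2}, \cite{Ro}). By \cite{HHF} this gives the resolution for even squares when $m\ge(\sqrt n-2)/4$.

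For nonsquare $n$, Nagata's conjecture, that $h_{(n,m)}(t)=0$ for $t\le m\sqrt n$, was recently proved in \cite{OAI} (see also \cite{T}). Kawamata--Viehweg vanishing then gives $h_{(n,m)}(t)$ for $t+3>(m+1)\sqrt n$. The degrees in between are not covered. For $n=15$ they fill an interval of length $0.87\ldots$, which contains an integer for most $m$.

Here we determine the Hilbert function and the resolution for $n=15$ and all $m$. We know of no published proof of either conjecture for all $m$ for any nonsquare $n>9$. We do not prove the conjectures for arbitrary $n$, since the numerical margins in the argument are special to fifteen points.

Four of the points will be made to collide, as in \cite{Hi1}, \cite{CM1} and \cite{Ev1}. This leaves a problem on $\PP^1\times\PP^1$ with eleven points, which we specialize to the nodes of a curve of geometric genus one. As in the work of Petrakiev \cite{P} and Dionne and Roth \cite{DR}, the obstruction to deforming this curve produces a ruled surface. Each node imposes conditions at two points of that surface (a ``2-throw'' in the sense of \cite{CM3}). We estimate the resulting systems by degenerating theta functions to the monomials of a triangle, an idea taken from \cite{OAI} in the form given in \cite{T}.

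Three things are added here. The nodes turn eleven conditions into twenty-two, which can be shared equally between two congruent triangles. The degeneration bounds the dimensions of the systems that vanishing theorems do not reach. Finally, a transversality lemma for syzygies gives the resolution.

\section{Conjectures and Main Result}

Write $x_+=\max\{x,0\}$. The first conjecture is a case of those in \cite{H1} and \cite{Hi2}. The second is from \cite{H2} and \cite{HHF}.

\begin{conjecture}\label{Hconj}
If $n\ge10$, then $h_{(n,m)}(t)=\bigl(\binom{t+2}2-n\binom{m+1}2\bigr)_+$ for all $t\ge0$.
\end{conjecture}

\begin{conjecture}\label{Rconj}
Let $n\ge10$, let $\alpha$ be the initial degree of $I_{(n,m)}$, and put $e=h_{(n,m)}(\alpha)$ and $\xi=2e-\alpha-2$. Then $I_{(n,m)}$ has minimal free resolution
\[
0\to R(-\alpha-2)^{\alpha+1-e}\oplus R(-\alpha-1)^{\xi_+}\to R(-\alpha-1)^{(-\xi)_+}\oplus R(-\alpha)^{e}\to I_{(n,m)}\to0 .
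\]
\end{conjecture}

Given Conjecture \ref{Hconj}, Conjecture \ref{Rconj} is equivalent to the multiplication map
\[
\mu:(I_{(n,m)})_\alpha\otimes R_1\to (I_{(n,m)})_{\alpha+1}
\]
having maximal rank (\cite[Section 2]{HHF}), that is, to $\dim\ker\mu\le\xi_+$.

\begin{theorem}\label{main}
Conjectures \ref{Hconj} and \ref{Rconj} hold for $n=15$ and every $m\ge1$.
\end{theorem}

Let $X$ be the blow up of $\PP^1\times\PP^1$ at eleven very general points, with rulings $F_1,F_2$, exceptional curves $E_i$ and canonical class $K$. We write $(a,b;c)$ for $aF_1+bF_2-c\sum E_i$. The asymptotic part of the proof is the following.

\begin{theorem}\label{arc}
Let $a,b,c$ be positive reals with $2ab=11c^2$ and $21/55\le c/b\le2/5$. Then $(a,b;c)$ is nef on $X$. Equivalently, $\OO(a,b)$ has maximal Seshadri constant at eleven very general points when $441/550\le a/b\le22/25$.
\end{theorem}

For other nef classes of square zero on blow ups of $\PP^1\times\PP^1$, see \cite{DR} and \cite{LU}.

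The surface $X$ is also the blow up of $\PP^2$ at very general points $p_0,\dots,p_{11}$. If $H$ is the class of a line and $e_i$ are the exceptional classes, the identification is
\[
F_1=6H-5e_0-\textstyle\sum_{i>0}e_i,\qquad F_2=H-e_0,\qquad E_i=H-e_0-e_i .
\]
Thus, with $m$ fixed,
\begin{equation}\label{dict}
L(d,M):=dH-Me_0-m\textstyle\sum_{i>0}e_i=(d-M,\ 6d-5M-11m;\ d-M-m).
\end{equation}
In these terms Theorem \ref{arc} says that $L(d,M)$ is nef if $d=\sqrt{M^2+11m^2}$ and $445/231\le M/m\le25/12$. Since $H$ is nef, the same is true for all larger $d$.

\section{A Degeneration}

By semicontinuity we may bound $h^0(X,L)$ using any eleven points over any field of characteristic zero. We use the field $\KK$ of Hahn series in $\tau$ with complex coefficients and real exponents. It is complete and algebraically closed, and $\val\tau=1$.

Let $D=\KK^*/q^{\ZZ}$ be a Tate curve and let $\eta\in\KK^*$. The quotient of $\KK^*\times\PP^1$ by $(x,y)\mapsto(qx,\eta y)$ is a ruled surface $\Sigma$ over $D$. Let $f$ be a fiber and $S$ the section $y=\infty$, so that $S^2=0$.

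\begin{lemma}\label{config}
Let $0<s_1<s_2<1$ be real. There is a curve of class $4F_1+5F_2$ over $\KK$ with eleven nodes whose proper transform $D$, on the blow up $X_0$ at the nodes, is a Tate curve with $\val q=1$. It can be chosen together with a number $0<\beta<1$ and a meromorphic function $\psi$ on $\KK^*$, satisfying $\psi(qx)=\eta\psi(x)$, so that:
\begin{itemize}
\item[(a)] Eleven of the $22$ points of $Z=D\cap\bigcup E_i$ lie on the circle $\val x=0$ and eleven on the circle $\val x=\beta$. On each circle they have distinct reductions.
\item[(b)] $\val\eta=\beta s_1+(1-\beta)s_2$. The function $\psi$ on the first circle, and $\tau^{-\beta s_1}\psi$ on the second, reduce to nonzero constants.
\item[(c)] The graph $\sigma\subset\Sigma$ of $\psi$ is numerically equivalent to $S+2f$, and its normal bundle is dual to $\NN=\OO_D(D)$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a rational $\beta$ with $1/(2-s_1)<\beta<1$. General complex curves $D_1\in|F_1+4F_2|$ and $D_2\in|3F_1+F_2|$ are smooth and rational, and they meet transversally in $13$ points. Both have positive anticanonical degree, so the nodes of $D_1\cup D_2$ can be smoothed independently. Keep eleven of them, and deform the other two to $uv=\tau^\beta$ and $uv=\tau^{1-\beta}$.

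After we normalize along the eleven nodes, the special fiber is a cycle formed by $D_1$ and $D_2$. Hence the generic fiber $D$ is a Tate curve with $\val q=1$, and the smooth points of the cycle on $D_1$ and on $D_2$ are the reductions of the two circles. This gives (a).

Let $\theta(x)=\prod_{i\ge0}(1-q^ix)\prod_{i\ge1}(1-q^i/x)$. Take for $\psi$ a constant multiple of
\[
\frac{\theta(x/z_1)\,\theta(x/z_2)}{\theta(x/w_1)\,\theta(x/w_2)},
\]
so that $\eta=z_1z_2/w_1w_2$. Here $z_1,w_1$ have valuations $(2\beta-1\pm\beta s_1)/2$, and $z_2,w_2$ have valuations $(1+\beta\pm(1-\beta)s_2)/2$. The first pair lies in $(0,\beta)$ and the second in $(\beta,1)$. For $0\le\val x\le1$ and $0<\val z<1$, the dominant part of $\theta(x/z)$ is $1-x/z$. This gives (b), for a suitable constant.

The normal bundle of $\sigma$ is $\OO_D(z_1+z_2+w_1+w_2)$. By adjunction, $\NN^{-1}=\OO_D(Z-A)$, where $A$ is cut by two general complex fibers of each ruling. The divisor $A$ has $10$ points on the first circle and $8$ on the second. So the product of the points of $Z-A$ has valuation $3\beta$ modulo $\ZZ$, as does $z_1z_2w_1w_2$. After multiplying $z_1$ by a unit we obtain (c) from Abel's theorem.
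\end{proof}

At a point of $\sigma$ take local coordinates $u,w$ with $\sigma=\{w=0\}$. A function has \emph{weighted order} at least $k$ there if it lies in the ideal $(u^pw^r:p+2r\ge k)$. This ideal does not depend on the choice of coordinates.

\begin{lemma}\label{triangles}
Let $j\ge1$, $l$ and $k$ be integers. One can choose $s_1,s_2$ so that the following holds for every line bundle on $\Sigma$ of numerical class $jS+lf$. Let $\rho$ be the dimension of the space of its sections having weighted order at least $k$ at the $22$ points of $\sigma$ over $Z$.
\begin{itemize}
\item[(a)] $\rho=0$ if $l<0$; $\rho\le1$ if $l=0$; and $\rho\le(j+1)l$ if $l>0$.
\end{itemize}
If $l,k\ge1$ and $\omega=\sqrt{22jl}-11k$, then moreover:
\begin{itemize}
\item[(b)] $\rho=0$ if $\omega<0$ and $j\ge11k$;
\item[(c)] $\rho\le(k+2)(\omega+1)+2$ if $0\le\omega\le22$ and $j>11k+22$;
\item[(d)] $\rho=(j+1)l-22\lfloor(k+1)^2/4\rfloor$ if $\omega>22$ and $j>11k+22$.
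\end{itemize}
\end{lemma}

\begin{proof}
For some $\gamma\in\KK^*$, the sections are the convergent series
\[
F=\sum_{i\in\ZZ}\sum_{t=0}^j c_{it}x^iy^t\quad\text{with}\quad F(qx,\eta y)=\gamma x^{-l}F(x,y),
\]
that is, with $\gamma c_{i+l,t}=q^i\eta^tc_{it}$. There are none if $l<0$. If $l=0$, choose $s_1,s_2$ so that $\val\eta$ is irrational; then only one monomial can occur. If $l>0$, there is a basis with one element for each $t$ and each class of $i$ modulo $l$. This proves (a).

In (b) and (c) put $w_0=\sqrt{22jl}$. In (d) choose $w_0$ with $11k+22<w_0<\min\{j,\sqrt{22jl}\}$. Let $s_2=w_0/j$, $\delta=s_2^2/22$ and $s_1=s_2-\delta$. Then $0<s_1<s_2<1$ and $\delta j\le l$, with equality in (b) and (c).

Put $g=\val\gamma$. To a basis element $F$ associate the pair
\[
\bigl(F(x,y),\ \tau^{-\beta g}F(\tau^\beta x,\tau^{\beta s_1}y)\bigr).
\]
Let $A_i$ and $B_i$ be the valuations of the coefficients of $x^iy^t$ in its two entries. Scale $F$ so that the least of all these numbers is $0$, and let $(\bar F_1,\bar F_2)$ be the reduction of the pair. The reductions of the basis elements are nonzero and have disjoint supports, so they are linearly independent. We have
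\[
B_i-A_i=\beta(i+s_1t-g),\qquad A_{i+l}-B_i=(1-\beta)(i+s_2t-g),
\]
and $i+s_1t\le i+s_2t\le i+l+s_1t$. So the sequence $\dots,A_i,B_i,A_{i+l},\dots$ first decreases and then increases. In the strip $0\le t\le j$ consider the triangles
\[
T_1:\ i+s_2t-\delta j\le g\le i+s_1t,\qquad T_2:\ i+s_1t\le g\le i+s_2t .
\]
When $\delta j=l$, each $\bar F_1$ is supported in $T_1$ and each $\bar F_2$ in $T_2$. In all cases, every interior lattice point $(i,t)$ of $T_1$ or $T_2$ gives a basis element reducing to a nonzero multiple of $(x^iy^t,0)$ or $(0,x^iy^t)$, respectively.

The conditions on $F$ are the vanishing of certain Taylor coefficients in the coordinates $x-x_0$ and $y-\psi(x)$, for $x_0\in Z$. After the rescaling above, their matrix has integral entries. By Lemma \ref{config}(a,b), its reduction imposes on each of $\bar F_1$ and $\bar F_2$ weighted order at least $k$ at eleven distinct points of the torus on a line $y=y_0$. The rank can only drop under reduction, so it is enough to study the two triangles separately.

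The triangles differ by a point reflection. The vertices of $T_2$ are $(g,0)$, $(g-s_1j,j)$ and $(g-s_2j,j)$. Its projection to the $i$-axis has length $w_0$, and its longest vertical chord has length $\delta j/s_2=w_0/22$. So the vertical chords of length at least $r$ lie over an interval of length $w_0-22r$, and there are none if this number is negative.

Filter the span of a set of monomials by order of vanishing along $y=y_0$. The span of $p$ distinct powers of $y$ has vanishing orders $0,\dots,p-1$ at $y_0$. Hence the $r$th graded piece is spanned by those $x^i$ whose column contains at least $r+1$ of the monomials. On this piece we impose vanishing to order $(k-2r)_+$ at eleven nonzero values of $x$.

In (b) and (c), the exponents in the $r$th piece lie in an interval of length $w_0-22r$. So each triangle contributes at most
\[
\sum_{r\ge0}\bigl(\lfloor w_0\rfloor+1-22r-11(k-2r)_+\bigr)_+
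\]
to $\rho$. This is $0$ if $\omega<0$. If $0\le\omega\le22$, each term with $2r\le k$ is at most $\omega+1$. Only one other term can be nonzero; it is at most $1$ for $k$ even and at most $(\omega-10)_+$ for $k$ odd. This gives (c).

In (d) use only the interior lattice points. For $2r<k$, the chords longer than $r+1$ lie over an open interval of length $w_0-22(r+1)>11(k-2r)$. So the $r$th piece contains $11(k-2r)$ consecutive powers of $x$, and all the conditions are independent. There are $\lfloor(k+1)^2/4\rfloor$ of them at each point.
\end{proof}

\begin{proposition}\label{bound}
Let $L=(a,b;c)$ be integral and let $j\ge1$. Put $l_j=5a+4b-22c+2j$ and $k_j=2j-c$. Then
\[
h^0(X,L)\le(a-4j-3)_+(b-5j-4)_++\rho,
\]
where $\rho$ satisfies the conclusions of Lemma \ref{triangles} for $j$, $l_j$ and $k_j$.
\end{proposition}

\begin{proof}
Take $X_0$, $D$, $\Sigma$ and $\sigma$ as in the lemmas. By Lemma \ref{config}(c), $\Sigma$ is the bundle of lines in an extension $0\to\NN\to V\to\OO_D\to0$, with $\sigma$ given by $\NN$.

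Move the eleven nodes over $\KK[[z]]$ with given velocities, and let $\mathcal X$ be the resulting family of blow ups. The normal bundle of $D$ in $\mathcal X$ is an extension of the same form. Its class is, up to sign, the image of the velocities under the coboundary map $H^0(\NN(Z)|_Z)\to H^1(\NN)$. Here $\NN(Z)$ is the normal bundle of the map $D\to\PP^1\times\PP^1$, and the tangent plane at a node is the sum of the normal lines to its two branches. Since $\NN(Z)$ has degree $18$, the coboundary is onto. We can therefore choose the velocities so that the blow up $\mathcal Y$ of $\mathcal X$ along $D$ has special fiber $X_0\cup\Sigma$, with $D$ glued to $\sigma$.

Let $\mathcal L_j$ be the pullback of $L$ to $\mathcal Y$, twisted by $-j\Sigma$. Its restriction to $X_0$ is $L-jD$. Its restriction to $\Sigma$ has numerical class $j\sigma+(L\cdot D)f=jS+l_jf$.

We claim that every section of $\mathcal L_j$ on $\mathcal Y$ restricts to a section on $\Sigma$ of weighted order at least $k_j$ over $Z$. Let $E=E_i\subset X_0$, with local equations $u=w=0$, where $w$ defines $X_0$. The ideals $J_s=(u^pw^r:p+2r\ge s)$ are globally defined. Since $E^2=-1$ on $X_0$ and $X_0\cdot E=-\Sigma\cdot E=-2$, the sheaf $J_s/J_{s+1}$ has a filtration with quotients $\OO_E(s)$. As $\mathcal L_j\cdot E=-k_j$, all sections of $\mathcal L_j$ lie in $J_{k_j}$. At the two points of $E\cap\Sigma$ the functions $u,w$ restrict to coordinates on $\Sigma$ with $\sigma=\{w=0\}$. This proves the claim.

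The sections of $\mathcal L_{j+1}$ restrict on the special fiber to a space of dimension at least $h^0(X,L)$. The image of this space on $X_0$ has dimension at most
\[
h^0(X_0,L-(j+1)D)\le(a-4j-3)_+(b-5j-4)_+ .
\]
A section vanishing on $X_0$ comes from a section of $\mathcal L_{j+1}(-X_0)\cong\mathcal L_j$. By the claim, such sections contribute at most $\rho$.
\end{proof}

For integral $L=(a,b;c)$ we put from now on
\[
\nu=\lfloor b/5\rfloor,\qquad u=a-4\nu,\qquad v=b-5\nu,\qquad k=2\nu-c .
\]
Since $D=(4,5;2)$ has $D^2=-4$ and $L-\nu D=(u,v;-k)$, we have
\begin{equation}\label{ident}
L^2=2uv+2\nu l_\nu-11k^2,\qquad \chi(L)=(u+1)(v+1)+\nu l_{\nu-1}-11k(k-1)/2 .
\end{equation}

\begin{corollary}\label{empty}
If $\nu\ge6$, $-1\le k\le\nu/11$ and $L^2<2uv$, then $h^0(X,L)\le1$.
\end{corollary}

\begin{proof}
By \eqref{ident}, $2\nu l_\nu<11k^2$. So either $l_\nu\le0$, or $k\ge1$ and $\sqrt{22\nu l_\nu}<11k$. Apply Proposition \ref{bound} with $j=\nu$.
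\end{proof}

\begin{proof}[Proof of Theorem \ref{arc}]
Nefness is a closed condition, so we may assume that $N=(a,b;c)$ lies in the open cone defined by $5a>4b$ and $21b/55<c<2b/5$. Suppose $N$ meets some curve negatively. Permuting the multiplicities of that curve gives effective classes, and their sum is an effective symmetric class $G$ with $N\cdot G<0$.

For small rational $\epsilon>0$, the class $N+\epsilon G$ lies in the cone and has negative square. Replace $N$ by a nearby rational symmetric class of positive square. We get a big rational class in the cone with negative square. Its sufficiently divisible multiples have $v=0$ and $1\le k<\nu/11$, which contradicts Corollary \ref{empty}.
\end{proof}

\section{Systems Near the Boundary}

By Theorem \ref{arc}, the class $N=\sqrt{15}\,H-2e_0-\sum_{i>0}e_i$ is nef. Put $\kappa=K\cdot N=13-3\sqrt{15}=1.3810\ldots$, and write $\lambda(L)=N\cdot L$. We do not show that the systems near $mN$ are nonspecial, but the following weaker statement is enough.

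\begin{proposition}\label{window}
Let $m\ge43$, $d\ge0$ and $-1\le i\le2$. Let $L=L(d,2m+i)$ and $\lambda=\lambda(L)$.
\begin{itemize}
\item[(a)] If $\lambda<0$, then $h^0(L)=0$.
\item[(b)] If $\lambda\ge1.43$, then $h^1(L)=0$.
\item[(c)] If $0\le\lambda\le1.43$, then $-0.7m\le\chi(L)\le0.74m+2$ and $h^1(L)\le m$. If also $i\le1$, then $h^0(L)\le m$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (a) holds because $N$ is nef. Write $L=mN+\epsilon H-ie_0$, so that $\epsilon=(\lambda+2i)/\sqrt{15}$. In (b),
\[
(L-K)^2=2(m+1)(\lambda-\kappa)+(\epsilon+3-\sqrt{15})^2-(i-1)^2\ge88\cdot0.048-4>0 .
\]
Also $(2m+i+1)/(m+1)$ lies between $445/231$ and $25/12$. So $L-K$ is nef and big, and Kawamata--Viehweg vanishing applies.

In (c), Riemann--Roch gives
\[
\chi(L)=(\lambda-\kappa/2)m+\bigl[1+(\epsilon^2+3\epsilon-i^2-i)/2\bigr].
\]
The bracket lies between $0$ and $2$, which gives the bounds on $\chi(L)$. From \eqref{dict} we obtain the following, with coefficients rounded:
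\begin{align*}
u&=0.08266\,m-0.9812\,\lambda+1.0377\,i+0.8\,v,\\
k&=0.02218\,m+0.3615\,\lambda-0.2770\,i-0.4\,v,\\
\nu&=0.44758\,m+0.3098\,\lambda-0.3803\,i-0.2\,v,\\
K\cdot L/2&=0.69052\,m-0.3873\,\lambda-0.2746\,i .
\end{align*}
(The first two coefficients of $m$ are $(74-19\sqrt{15})/5$ and $(7\sqrt{15}-27)/5$.) Since $0\le v\le4$, we get $u>0$ and $k\ge-1$, with $k\ge0$ if $i\le1$. We also get $m\ge45(k-0.8)$ and $\nu\ge0.44m-2$. Hence $\nu\ge11k$, and $\nu-1>11k$ if $k\ge3$.

If $L^2<2uv$, Corollary \ref{empty} gives $h^0\le1$, and so $h^1\le0.7m+1\le m$. Assume then that $L^2\ge2uv$. Proposition \ref{bound} with $j=\nu-1$ gives
\[
h^0(L)\le(u+1)(v+1)+\rho,
\]
where the parameters in Lemma \ref{triangles} are $\nu-1$, $l=l_{\nu-1}$ and $k-2$. There are three cases.

\emph{Case 1: $l\le0$, or $k\ge3$ and $\omega<0$.} Then $\rho\le1$. Since $\chi(L)\ge uv+1-K\cdot L/2$,
\[
h^1\le u+v+1+K\cdot L/2\le0.774m+9.8<m+1 .
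\]
Also $h^0\le5u+6$, which is at most $41$ if $u\le7$. If $u\ge8$ and $i\le1$, then $u\le0.0827m+4.24$ gives $m>5u+5$.

\emph{Case 2: $l>0$, and either $k\le2$ or $\omega>22$.} Lemma \ref{triangles}(a,d) and \eqref{ident} give $h^1\le11\,|\lfloor k/2\rfloor|\le m$. If $k$ is $0$ or $1$, then $h^0=\chi(L)\le m$. If $k\ge2$, then $m\ge54$ and $h^0\le0.74m+2+5.5k\le0.863m+6.4\le m$.

\emph{Case 3: $l>0$, $k\ge3$ and $0\le\omega\le22$.} Then $m\ge99$ and $\rho\le k(\omega+1)+2\le23k+2$. The formulas for $u$ and $k$ give
\begin{align*}
h^0&\le5u+23k+7\le0.924m&&\text{if } v=4,\\
h^0&\le4u+23k+6\le0.841m+15\le m&&\text{if } v\le3 .
\end{align*}
Finally, $\nu l\ge(11(k-2)+\omega)^2/22\ge11(k-2)^2/2+(k-2)\omega$. So by \eqref{ident},
\[
h^1\le k+2+2\omega+11(3k-4)/2\le17.5k+24\le0.39m+38\le m.\qedhere
\]
\end{proof}

\section{Colliding Four Points}

Take affine coordinates $x,y$ centered at $p_0$, with all the $p_i$ in the affine plane. Let $V(d,M)=H^0(L(d,M))$, viewed as a space of polynomials of degree at most $d$. Let $S_r$ denote the forms of degree $r$ in $x,y$, and let $U\subset S_{2m}$ be the symmetric forms. Thus $U$ is the $m$th symmetric power of $\langle xy,\,x^2+y^2\rangle$, and it has codimension $m$.

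We identify a pair $(f,g)$ of forms with $f\otimes x+g\otimes y$, and let $\pi:S_{2m}\otimes S_1\to S_{2m+1}$ be multiplication. Part (a) of the next lemma is a case of the transversality lemma of \cite{Hi1} and \cite{CM1}. Part (b) is false for arbitrary subspaces.

\begin{lemma}\label{trans}
Let $\phi\in SL_2$ be general with respect to the subspace $W$.
\begin{itemize}
\item[(a)] If $W\subset S_{2m}$, then $\dim(W\cap\phi U)=(\dim W-m)_+$.
\item[(b)] If $W\subset S_{2m}\otimes S_1$ satisfies $\dim\pi(W)\le m$ or $\dim(W\cap\ker\pi)\ge m$, then $\dim(W\cap(\phi U\otimes S_1))=(\dim W-2m)_+$.
\end{itemize}
\end{lemma}

\begin{proof}
Only the upper bounds need proof. By semicontinuity and Borel's fixed point theorem, we may replace $W$ by a subspace in its orbit closure that is fixed by the stabilizer of $\langle x\rangle$, and take $\phi=1$. A fixed subspace of dimension $s$ in $S_r$ consists of the forms of degree less than $s$ in $y$. This gives (a).

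For (b), let $a=\dim(W\cap\ker\pi)$ and $b=\dim\pi(W)$. We first reduce to the case $a\ge b$. If $a<b\le m$, add elements of $\ker\pi$ to $W$ until $a=b$; the dimension stays at most $2m$. If $m\le a<b$, shrink $W$, keeping $W\cap\ker\pi$, until $a=b$; the dimension stays at least $2m$. In both cases the assertion for the new space implies that for $W$.

The inequality $a\ge b$ persists in the orbit closure, so we may now take $W$ to be fixed. It is then spanned by weight vectors $(c_1x^{2m-r}y^r,c_2x^{2m+1-r}y^{r-1})$. Such a vector has $r<b$ if it is not in $\ker\pi$, and $r\le a$ if it is in $\ker\pi\cong S_{2m-1}$. So every $(f,g)\in W$ has $\deg_yf\le a$, and $p=xf+yg$ has $\deg_yp<b$.

If $f$ and $g$ are symmetric, then
\[
(x^2-y^2)f=x\,p(x,y)-y\,p(y,x).
\]
Hence $p$ determines $(f,g)$, and $y\,p(y,x)$ has degree at most $a+2$ in $y$. Thus $p$ involves only powers $y^r$ with $2m-a\le r<b$. There are at most $(a+b-2m)_+$ of these.
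\end{proof}

\begin{lemma}\label{collide}
Let $d\ge1$, and put
\[
A=L(d-1,2m-1),\quad B=L(d,2m+1),\quad A'=L(d-1,2m),\quad B'=L(d,2m+2).
\]
\begin{itemize}
\item[(a)] $h_{(15,m)}(d)\le\max\{h^0(L(d,2m))-m,\ h^0(L(d,2m+1))\}$.
\item[(b)] If $h^0(B)\le m$ or $h^1(A')\le m$, then the kernel of $(I_{(15,m)})_d\otimes R_1\to R_{d+1}$ has dimension at most $\max\{h^0(A)+h^0(B)-2m,\ h^0(A')+h^0(B')\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Use $p_1,\dots,p_{11}$ and the four points defined by $xy=2z^2$ and $x^2+y^2=5z^2$, and let $z\to0$. Suppose $F\in\CC[[z]][x,y]$ has multiplicity $m$ at the four points. Then its lowest order part in $x,y,z$ is a ternary form with multiplicity $m$ at the base points of the pencil $\langle xy-2z^2,\,x^2+y^2-5z^2\rangle$. Such a form has degree at least $2m$, and in degree $2m$ it is a polynomial in the two conics. So $F|_{z=0}$ has order at least $2m$, and its part of degree $2m$ lies in $U$. After a linear change of the four points we may replace $U$ by $\phi U$, with $\phi$ general.

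The limit of the spaces of polynomials of degree at most $d$ with multiplicity $m$ at the fifteen points has dimension at least $h_{(15,m)}(d)$. By the above, its dimension is at most $\dim V(d,2m+1)+\dim(W\cap\phi U)$, where $W=V(d,2m)/V(d,2m+1)\subset S_{2m}$. So (a) follows from Lemma \ref{trans}(a).

A linear syzygy is a pair $(f,g)$ in the system with $\deg(xf+yg)\le d$. Let $T_M$ be the space of such pairs in $V(d,M)$, and let $W=T_{2m}/T_{2m+1}\subset S_{2m}\otimes S_1$. As before, the kernel in (b) has dimension at most
\[
\dim T_{2m+1}+\dim(W\cap(\phi U\otimes S_1)).
\]
The maps $p\mapsto(yp,-xp)$ and $(f,g)\mapsto xf+yg$ give exact sequences
\[
0\to V(d-1,M-1)\to T_M\to V(d,M+1).
\]
Hence $\dim T_{2m}\le h^0(A)+h^0(B)$ and $\dim T_{2m+1}\le h^0(A')+h^0(B')$. They also give $\dim\pi(W)\le h^0(B)$ and
\[
\dim(W\cap\ker\pi)\ge h^0(A)-h^0(A')\ge2m-h^1(A').
\]
So Lemma \ref{trans}(b) applies, and (b) follows.
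\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\chi_d=\binom{d+2}2-15\binom{m+1}2$. We always have $h_{(15,m)}(d)\ge(\chi_d)_+$, and equality holds for $m\le42$ by \cite[Theorem 31]{D1}. Let $m\ge43$. We have $\chi(L(d,2m))=\chi_d+m$ and $\chi(L(d,2m+1))=\chi_d-m-1$. By Proposition \ref{window}, the first system has $h^0\le m$ or $h^1=0$, and the second has $h^0=0$ or $h^1\le m$. So Lemma \ref{collide}(a) gives $h_{(15,m)}(d)\le(\chi_d)_+$. This proves Conjecture \ref{Hconj}.

For Conjecture \ref{Rconj} we may assume $m\ge4$, by \cite{GGR}, \cite{Id} and \cite{BI}. Then $\chi_{4m}>0$, so $J=4m-\alpha\ge0$. Take $d=\alpha$ in Lemma \ref{collide}(b). It is enough to show:
\begin{itemize}
\item[(I)] $h^0(A)+h^0(B)\le\xi_++2m$;
\item[(II)] $h^0(A')+h^0(B')\le\xi_+$;
\item[(III)] $h^0(B)\le m$ or $h^1(A')\le m$.
\end{itemize}
Direct computation gives
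\begin{equation}\label{chis}
\begin{gathered}
\chi(A)+\chi(B)=\xi+2m,\qquad\chi(A)-\chi(B)=J,\\
\chi(A')=\chi(A)-2m,\qquad\chi(B')=\chi(B)-2m-2 .
\end{gathered}
\end{equation}
The cases $4\le m\le42$ are checked in Section \ref{table}. Let $m\ge43$. Then $J\le0.13m$, and $\lambda(A)-\lambda(B)=\lambda(A')-\lambda(B')=4-\sqrt{15}$ lies between $0$ and $0.13$. We apply Proposition \ref{window} repeatedly.

If $\lambda(B)\ge1.43$, then $h^1(A)=h^1(B)=0$ and (I) holds. Otherwise $h^0(B)\le m$. Then $h^0(A)\le m$ as well. This is immediate unless $\lambda(A)>1.43$, and in that case $\lambda(B)\ge0$, so $h^0(A)=\chi(B)+J\le0.87m+2\le m$. This proves (I).

If $\lambda(A')<0$, then $h^0(A')=h^0(B')=0$ and (II) holds. Otherwise $h^1(A')\le m$. Then $h^1(B')\le m$ as well. This is immediate unless $\lambda(B')<0$, and in that case $\lambda(A')<0.13$, so $h^1(B')=-\chi(A')+J+2\le0.83m+2\le m$. By \eqref{chis} we get $h^0(A')+h^0(B')\le\xi-2$. This proves (II).

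If (III) failed, we would have $h^1(B)=0$ and $h^0(A')=0$, and hence $\chi(B)-\chi(A')>2m$. But $\chi(B)-\chi(A')=2m-J$ by \eqref{chis}.
\end{proof}

\section{Table}\label{table}

Here we check (I)--(III) for $4\le m\le42$. For $L=L(4m-s,2m+i)$, Proposition \ref{bound} and Lemma \ref{triangles}(a) give, for every $j\ge1$,
\[
h^0(L)\le(2m-s-i-4j-3)_+\,(3m-6s-5i-5j-4)_++\rho .
\]
Here $l=2j-7s-3i$, and we may take $\rho$ to be $0$, $1$ or $(j+1)l$ according as $l$ is negative, zero or positive. For $A,B,A',B'$ the pair $(s,i)$ is $(J+1,-1)$, $(J,1)$, $(J+1,0)$, $(J,2)$, respectively. The table lists upper bounds for $h^0$ of these four systems. All but the three starred entries are obtained by minimizing the bound over $j$.

\begin{center}\small
\begin{tabular}{rrr|rrrr||rrr|rrrr}
$m$&$\alpha$&$\xi$&$A$&$B$&$A'$&$B'$&$m$&$\alpha$&$\xi$&$A$&$B$&$A'$&$B'$\\\hline
4&16&$-12$&1&0&0&0&24&94&24&37&35&0&1\\
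5&20&$-10$&1&2&0&0&25&98&50&51&49&12&1\\
6&24&$-6$&4&3&0&0&26&102&78&66&64&14&11\\
7&28&0&$7^*$&7&0&0&27&105&$-105$&0&0&0&0\\
8&32&8&12&12&0&0&28&109&$-81$&2&1&0&0\\
9&36&18&$18^*$&18&4&1&29&113&$-55$&14&1&0&0\\
10&40&30&25&25&5&4&30&117&$-27$&18&16&0&0\\
11&44&44&$33^*$&33&11&10&31&121&3&34&31&0&0\\
12&47&$-37$&0&1&0&0&32&125&35&51&48&1&0\\
13&51&$-27$&6&1&0&0&33&129&69&69&66&4&12\\
14&55&$-15$&7&7&0&0&34&133&105&88&85&21&15\\
15&59&$-1$&15&14&0&0&35&136&$-132$&1&0&0&0\\
16&63&15&24&23&1&0&36&140&$-100$&1&0&0&0\\
17&67&33&34&33&1&4&37&144&$-66$&7&17&0&0\\
18&71&53&45&44&10&8&38&148&$-30$&26&21&0&0\\
19&75&75&57&56&19&16&39&152&8&45&41&0&0\\
20&78&$-60$&1&0&0&0&40&156&48&66&62&4&1\\
21&82&$-42$&2&8&0&0&41&160&90&88&84&19&1\\
22&86&$-22$&13&10&0&0&42&164&134&111&107&27&22\\
23&90&0&24&22&0&0&&&&&&&
\end{tabular}
\end{center}

The starred entries assert that $A_m=(2m,3m-1;m)$ has $h^1=0$ for $m=7,9,11$. By \cite{D2}, a plane system with all multiplicities but one equal to $7$ is special only if it is $(-1)$-special. The system $A_7$ has degree $27$ and multiplicities $13,7,\dots,7$. Since $27\ge13+7+7$, it meets every $(-1)$-curve nonnegatively, so $h^1(A_7)=0$. Moreover $A_m-A_{m-1}=(2,3;1)$ is the class of a smooth curve of genus two, on which $A_m$ has degree $m-2$. Restricting to this curve gives $h^1(A_m)=0$ for all $m\ge7$.

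Conditions (I) and (II) can now be read off each row. When $\xi<0$ the table gives $h^0(B)\le m$. When $\xi\ge0$ it gives $2h^0(A')\le\xi$, and then $h^1(A')\le m$ because $\chi(A')=(\xi+J)/2-m$. So (III) holds as well.

\end{document}
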